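\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=0.8in]{geometry}
\usepackage[colorlinks]{hyperref}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\p{\partial}
\def\d{\mathop{}\!\mathrm{d}}
\def\eps{\varepsilon}
\def\div{\mathrm{div}}
\def\R{\mathbb{R}}
\def\T{{\mathbb{T}^3}}
\def\L{\mathcal{L}}
\def\Q{\mathcal{Q}}
\def\W{\mathsf{W}}
\def\jv{\langle v\rangle}

\begin{document}
\title[Anomalous Entropy Production for Vlasov-Maxwell-Boltzmann]
{Anomalous Entropy Production for the Vlasov-Maxwell-Boltzmann System:\\ Non-Renormalized Solutions in the Vanishing Diffusion Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-species non-relativistic Vlasov-Maxwell-Boltzmann system has a dissipative anomaly. Both species start exactly at the global Maxwellian, the initial electromagnetic field is H\"older continuous and arbitrarily small, and there is no external force. When a velocity diffusion $\nu\Delta_v$ is added, the system has a unique solution with Gaussian decay on a time interval independent of $\nu$. The entropy produced by the diffusion stays bounded away from zero as $\nu\to0$. Every limit is a bounded weak solution which conserves mass, momentum and energy, violates the entropy identity, and is not a renormalized solution. The result holds for cutoff hard potentials, for hard spheres, and for the collisionless Vlasov-Maxwell system. The mechanism is an infinite sequence of Cherenkov resonances crossed in finite time.

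\smallskip\noindent\textsc{Keywords}. Vlasov-Maxwell-Boltzmann system; Renormalized solutions; Anomalous dissipation; Spontaneous stochasticity; Cherenkov resonance

\smallskip\noindent\textsc{2020 Mathematics Subject Classification}. 35Q20, 35Q61, 35Q83, 35Q84, 82D10
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The two-species Vlasov-Maxwell-Boltzmann system and its vanishing diffusion limit}

Let $f^\pm(t,x,v)\ge0$ be the phase-space densities of two species with equal masses and opposite charges, where $x\in\T=(\R/2\pi\mathbb Z)^3$ and $v\in\R^3$. For $0\le\nu\le1$ we consider
\begin{equation}\label{VMB}\tag*{(VMB)$_\nu$}
\left\{\begin{aligned}
&\p_tf^\pm+v\cdot\nabla_xf^\pm\pm(E+v\times B)\cdot\nabla_vf^\pm=Q(f^\pm,f^++f^-)+\nu\Delta_vf^\pm,\\
&\p_tE-\nabla_x\times B=-\textstyle\int_{\R^3}v(f^+-f^-)\d v,\qquad \div_xE=\int_{\R^3}(f^+-f^-)\d v,\\
&\p_tB+\nabla_x\times E=0,\qquad\div_xB=0 .
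\end{aligned}\right.
\end{equation}
The case $\nu=0$ is the Vlasov-Maxwell-Boltzmann (VMB) system. The term $\nu\Delta_v$ is the simplest model of weak grazing collisions, and it is also a natural regularization, see \cite{DL-FPB}. The collision operator is
\[
Q(f,h)=Q_+(f,h)-Q_-(f,h)=\int_{\R^3}\int_{\mathbb S^2}(f'h'_*-fh_*)\,b(v-v_*,\sigma)\d\sigma\d v_*,
\]
with $v'=v-[(v-v_*)\cdot\sigma]\sigma$ and $v'_*=v_*+[(v-v_*)\cdot\sigma]\sigma$. We assume that $b(z,\sigma)\ge0$ depends only on $|z|$ and $|z\cdot\sigma|$, and that
\begin{equation}\label{kernel}
\int_{\mathbb S^2}b(z,\sigma)\d\sigma\le C_b(1+|z|).
\end{equation}
This covers cutoff hard potentials and hard spheres. It also covers $b=0$, the Vlasov-Maxwell system.

For $f=(f^+,f^-)$, the entropy and its collisional dissipation are
\[
\mathcal H(f)=\sum_\pm\iint f^\pm\ln f^\pm\d v\d x,\qquad
\mathcal D(f)=\frac14\sum_{g,h}\int b\,(g'h'_*-gh_*)\ln\frac{g'h'_*}{gh_*}\d\sigma\d v_*\d v\d x,
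\]
where each of $g,h$ runs over $f^+,f^-$. Smooth solutions satisfy
\begin{equation}\label{Hid}
\mathcal H(f(t))+\int_0^t\mathcal D(f)\d s+\nu\sum_\pm\int_0^t\!\!\iint\frac{|\nabla_vf^\pm|^2}{f^\pm}\d v\d x\d s=\mathcal H(f(0)).
\end{equation}
We ask whether the last term on the left tends to zero with $\nu$, and whether the limit $\nu\to0$ yields a renormalized solution of VMB. We show that both answers are negative, even arbitrarily close to equilibrium.

\subsection{Historical remarks}

For smooth data near a Maxwellian, Guo \cite{Guo} constructed global solutions of VMB. In that setting Jiang and Luo \cite{JL}, and Jiang, Luo and Zhang \cite{JLZ}, justified the limit to the incompressible Navier-Stokes-Fourier-Maxwell system with Ohm's law. The introduction of \cite{JLZ}, which is our starting point, singles out the basic obstacle beyond that setting: the physical a priori bounds are not known to produce renormalized solutions.

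Renormalized solutions exist for the Boltzmann equation \cite{DL-B} and for the Vlasov-Poisson-Boltzmann system \cite{Lions}. In the second case the force has a derivative in $L^1$, so the transport theory of \cite{DL-ODE} applies. Maxwell's equations give no such regularity. DiPerna and Lions \cite{DL-VM} constructed weak solutions of the Vlasov-Maxwell system, but their argument does not show that these are renormalized. For VMB with angular cutoff, Lions \cite{Lions} obtained measure-valued solutions only. Ars\'enio and Saint-Raymond \cite{AS-note} obtained renormalized solutions with a defect measure for long-range interactions. In \cite{AS} they record the cutoff case as open, because approximation schemes are not known to converge to renormalized solutions. Their hydrodynamic limit theorems assume that such solutions exist. For positive results on Newton's equations with rough forces, see \cite{CJ}, and \cite{JM} for relativistic particles.

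The same question arises in plasma turbulence. A cascade in phase space is expected to produce entropy at a rate independent of the collision frequency \cite{Sch}. Eyink \cite{Eyink} formulated this as a dissipative anomaly for weak solutions of the Vlasov-Maxwell system, in analogy with Onsager's conjecture. He, and Bardos, Besse and Nguyen \cite{BBN}, found regularity conditions which exclude the anomaly. In fluid mechanics, anomalous dissipation has been proved for passive scalars in prescribed velocity fields \cite{DEIJ,CCS,EL,JS}, and for the forced Navier-Stokes equations \cite{BD}. We know of no earlier proof of an anomaly in the vanishing diffusion limit of a kinetic equation with a self-consistent field.

\subsection{The initial data}

Fix $\alpha=\frac1{100}$. For integers $m\ge1$ put
\begin{equation}\label{param}
N_m=2^{m^2},\qquad \eps_m=N_m^{-\alpha},\qquad w_m=N_m^{-\frac12-\alpha},\qquad \theta_m=N_m^{-1}\lfloor m/w_{m+1}\rfloor .
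\end{equation}
Then, as $m\to\infty$,
\begin{equation}\label{sizes}
N_{m\pm1}=N_m^{1+o(1)},\qquad N_m^{-\frac12+\alpha}\le\theta_m\le N_m^{-\frac12+\alpha+o(1)},\qquad N_m\theta_mw_{m+1}=m+O(w_{m+1}).
\end{equation}
Fix $m_0$ so large that $w_m^2/\theta_m$ decreases for $m\ge m_0$, and that
\begin{equation}\label{m0}
\sum_{m\ge m_0}\eps_m\le\tfrac1{100},\qquad\theta_{m_0}\le\tfrac1{100},\qquad \frac{\theta_{m+1}}{\theta_m}+\frac{w_{m+1}}{w_m}\le2^{-m/2}\quad(m\ge m_0).
\end{equation}
Define
\[
k_m=N_m(1,\theta_m,0)\in\mathbb Z^3,\qquad\omega_m=k_m/|k_m|,\qquad\psi_m(t,x)=k_m\cdot x-|k_m|t,
\]
and the two profiles
\begin{equation}\label{chi}
\chi(y)=\sum_{j=1,3,5,\dots}j^{-3/2}\cos(jy-\tfrac\pi4),\qquad\Lambda(y)=\sum_{j=1,3,5,\dots}j^{-2}\cos(jy).
\end{equation}
The function $\chi$ and its partial sums are bounded by $2$ and are uniformly $\frac12$-H\"older. The function $\Lambda$ is a triangular wave, with slopes $\pm\frac\pi4$ and corners at $\pi\mathbb Z$. For $\delta\in(0,1]$ let $F^0=(E^0,B^0)$ be given by
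\begin{equation}\label{F0}
E^0=\delta e_1+\delta\sum_{m\ge m_0}\eps_m\chi(\psi_m)\,e_3\times\omega_m,\qquad B^0=\delta\sum_{m\ge m_0}\eps_m\chi(\psi_m)\,e_3 .
\end{equation}
This is a divergence-free solution of Maxwell's equations in vacuum, with $|F^0|\le2$ and $\|F^0\|_{C^\alpha_{t,x}}\le C\delta$. Our initial data, which do not depend on $\nu$, are
\begin{equation}\label{data}
f^\pm(0)=M(v)=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad(E,B)(0)=F^0(0).
\end{equation}

\subsection{Notations and main results}

We write $A\lesssim A'$ for $A\le CA'$, $\jv=(1+|v|^2)^{1/2}$, and $\|\cdot\|$ for the $L^2$ norm in $x$ or in $(x,v)$. For $F=(E,B)$ we set
\[
K[F]=E+v\times B,\qquad\L=\p_t+v\cdot\nabla_x-\nu\Delta_v,\qquad\Q^\pm(f)=Q(f^\pm,f^++f^-).
\]
Since $\div_vK[F]=0$, the term $K[F]\cdot\nabla_vu$ is read as $\div_v(K[F]u)$. A function is \emph{planar} if it does not depend on $x_3$. The Littlewood-Paley projections in $x$ are denoted by $P_N$, $N=2,4,8,\dots$, where $P_2$ contains the low frequencies. The symbol $\log$ means $\log_2$.

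\begin{definition}
A \emph{Gaussian solution} on $[0,T]$ is a distributional solution $(f,F)$ of \ref{VMB} with the data \eqref{data}, such that $F\in L^\infty(0,T;L^2)$ and $0\le f^\pm\le Ce^{-c|v|^2}$ for some $C,c>0$. When $\nu=0$, it is \emph{renormalized} on $(0,t)$ if
\[
(\p_t+v\cdot\nabla_x\pm K[F]\cdot\nabla_v)\beta(f^\pm)=\beta'(f^\pm)\Q^\pm(f)
\]
in distributions on $(0,t)\times\T\times\R^3$, for all $\beta\in C^1([0,\infty))$ with $(1+z)\beta'(z)$ bounded.
\end{definition}

Gaussian solutions are taken weakly continuous in time. They are bounded, so the growth condition on $\beta$ plays no role.

\begin{theorem}\label{Main}
Assume \eqref{kernel}. There is $T>0$, depending only on $C_b$, such that for every $\delta\in(0,1]$ there is $t_\delta\in(0,T]$ with the following properties.
\begin{enumerate}
\item For each $\nu\in(0,1]$ there is a unique Gaussian solution $(f_\nu,F_\nu)$ on $[0,T]$. It satisfies $0\le f_\nu^\pm\le e^{3-|v|^2/4}$.
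\item For every $t\in(0,t_\delta]$,
\begin{equation}\label{anomaly}
\liminf_{\nu\to0}\ \nu\int_0^t\!\!\iint\frac{|\nabla_vf_\nu^+|^2}{f_\nu^+}\d v\d x\d s\ \ge\ t^{7/2}.
\end{equation}
\item Every sequence $\nu\to0$ has a subsequence along which $f_\nu(t)\rightharpoonup f(t)$ in $L^2$ for each $t$, and $F_\nu\to F$ in $C([0,T];L^2)$. Every such limit is a Gaussian solution of the VMB system which conserves mass, total momentum and total energy. It satisfies
\begin{equation}\label{strict}
\mathcal H(f(t))+\int_0^t\mathcal D(f)\d s\le\mathcal H(f(0))-t^{7/2},\qquad0<t\le t_\delta,
\end{equation}
and it is not renormalized on any interval $(0,t)$.
\end{enumerate}
\end{theorem}

Thus the vanishing diffusion method cannot give an existence theorem for renormalized solutions of VMB. The failure is not caused by concentration or by large velocities, since every term of the equation is integrable. For $b=0$ the theorem gives bounded, energy-conserving weak solutions of the Vlasov-Maxwell system which do not conserve entropy.

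We also state what is not proved. The theorem does not exclude that some other procedure yields a renormalized solution with the data \eqref{data}, so the existence problem itself remains open. The construction uses particles faster than light, and it says nothing about the relativistic system. Such particles are the typical ones in the hydrodynamic scaling of \cite{JL,JLZ}, where the ratio of the thermal speed to the speed of light is $1/\eps$. The exponents $\frac1{100}$ and $\frac72$ are not optimized.

\subsection{Main ideas and novelties}

A plane wave with direction $\omega$ acts efficiently on a particle only near the Cherenkov resonance $v\cdot\omega=1$. The constant field $\delta e_1$ carries the particles through the resonances of the waves in \eqref{F0}, and these accumulate at $v_1=1$. Each crossing gives a kick, and the kicks amplify the distance between nearby trajectories. We run the stochastic characteristics backward in time and show that arbitrarily weak noise is amplified to a size independent of $\nu$. The fluctuation-dissipation relation of Drivas and Eyink \cite{DE} turns this into dissipation, as in \cite{JS}. The alternation of kicks and free flight is a kinetic analogue of the alternating shear flows of \cite{DEIJ,EL}. The profile $\chi$ is chosen so that the kick is piecewise linear, like the shears in those papers.

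The main difficulty is that the field is not prescribed. The particles radiate an additional field $G=F-F^0$, and it must be controlled without any derivative of $f$. Non-resonant smoothing \cite{BGP} is not available, because resonant particles are present. We proceed in three steps.
\begin{enumerate}
\item We split $P_NG$ into angular sectors of width $N^{-1/2}$, as in \cite{SSS}, and prove an averaging estimate in $L^\infty$ on each sector. For planar solutions this shows that $P_NG$ is a derivative along free transport, up to an error which decays like a power of $N$.
\item We do not obtain $G\in L^\infty$, so a Gaussian is not a supersolution. We correct the kinetic energy by a bounded function, using a paracontrolled ansatz in the spirit of \cite{GIP}. This gives a Gaussian barrier, uniformly in $\nu$.
\item We show that the amplification survives every perturbation $G$ which obeys these bounds.
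\end{enumerate}

\subsection{Organization of this paper}

Section \ref{S2} explains the choice of parameters. Section \ref{S3} collects elementary tools. In Section \ref{S4} we state the key estimates, construct the solutions and prove Theorem \ref{Main}. The key estimates are proved in Section \ref{S5}.

\section{Formal Analysis: The Resonant Cascade}\label{S2}

This section is heuristic and is not used in the proofs. The $m$-th wave exerts the force
\begin{equation}\label{force}
\delta\eps_m\chi(\psi_m)\,(v-\omega_m)\times e_3 .
\end{equation}
Consider a particle with $v_1$ close to $1$, $v_2\in[1,2]$ and $\dot v_1=\gamma\approx\delta$. Then $(v-\omega_m)\times e_3\approx v_2e_1$. Along the trajectory, $\psi_m$ is stationary when $v_1\approx1-\theta_mv_2$. Let $\varphi_m$ be its value at that time. The stationary phase formula and \eqref{chi} give the kick
\[
\delta v_2\sqrt{2\pi/\gamma}\;w_m\Lambda(\varphi_m)\,e_1 .
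\]

Now follow two nearby particles backward in time. Suppose that their velocities differ by $w_{m+1}y_{m+1}e_1$ after the kick $m+1$. The flight to the kick $m$ lasts about $\theta_mv_2/\gamma$. By \eqref{sizes}, the two phases $\varphi_m$ then differ by about $m(v_2/\gamma)|y_{m+1}|$. Therefore
\begin{equation}\label{Gamma}
|y_m|\approx\Gamma m\,|y_{m+1}|,\qquad\Gamma=\Gamma(v_2,\gamma):=\tfrac\pi4\sqrt{2\pi}\,\delta v_2^2\gamma^{-3/2}.
\end{equation}
Since $\sum\theta_m<\infty$, an arbitrarily small separation reaches a fixed size in a bounded time.

\section{Preliminaries}\label{S3}

\subsection{Estimates on collision operators}

For $a>0$ let $\|u\|_a^2=\iint|u|^2e^{a|v|^2/2}\d v\d x$.

\begin{lemma}\label{LQ}
Let $\mu=e^{-a|v|^2/2}$ and $|h|\le\mu$. Then $Q_+(\mu,\mu)\lesssim\jv\mu$. If $\mathsf Q$ is any of $Q_\pm(u,h)$, $Q_\pm(h,u)$, then
\[
\iint|\mathsf Q|\,|\phi|\,\mu^{-1}\d v\d x\lesssim\|\jv^{1/2}u\|_a\|\jv^{1/2}\phi\|_a .
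\]
The constants depend only on $C_b$ and on a positive lower bound for $a$.
\end{lemma}

\begin{proof}
The first claim follows from $\mu'\mu_*'=\mu\mu_*$ and \eqref{kernel}. The loss terms are bounded directly by \eqref{kernel}. For $Q_+(u,h)$, the pre-post collisional change of variables gives the bound $\int b\,|u|\,|\phi'|\,\mu_*/\mu'$. We have
\[
\mu_*/\mu'=(\mu_*/\mu)^{1/2}(\mu_*'/\mu')^{1/2},
\]
so the Cauchy-Schwarz inequality and \eqref{kernel} give the claim. For $Q_+(h,u)$, exchange the roles of $v$ and $v_*$.
\end{proof}

\subsection{The chain rule and the entropy identity}

\begin{lemma}\label{Lchain}
Let $\nu>0$ and $F\in L^\infty(0,T;L^2)$. Let $u$ and $S$ be bounded in modulus by Gaussians, and let $(\L\pm K[F]\cdot\nabla_v)u=S$. Then $u\in C([0,T];L^2)$, $\nabla_vu\in L^2_{t,x,v}$, and for $\beta\in C^2$,
\[
(\L\pm K[F]\cdot\nabla_v)\beta(u)=\beta'(u)S-\nu\beta''(u)|\nabla_vu|^2 .
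\]
In particular $u$ is determined by $u(0)$, $F$ and $S$, and
\begin{equation}\label{L2id}
\|u(t)\|^2+2\nu\int_0^t\|\nabla_vu\|^2\d s=\|u(0)\|^2+2\int_0^t\!\!\iint Su\d v\d x\d s .
\end{equation}
\end{lemma}

\begin{proof}
We have $\L u=S\mp\div_v(K[F]u)$ with $K[F]u\in L^2$. Mollification in $x$ commutes with $\L$. The mollified function solves a heat equation in $v$ with right-hand side in $L^2_{t,x}H^{-1}_v$, so it satisfies the energy identity and the chain rule. The energy identity for differences shows that the mollified functions converge in $C_tL^2\cap L^2_{t,x}H^1_v$. We pass to the limit and use $\beta'(u)K[F]\cdot\nabla_vu=\div_v(K[F]\beta(u))$.
\end{proof}

\begin{lemma}\label{Lent}
Let $(f,F)$ be a Gaussian solution. If $\nu>0$, then \eqref{Hid} holds for all $t$. Suppose instead that $\nu=0$, that $f$ is renormalized on $(0,t_0)$, and that $f^\pm(t)\to M$ in $L^2$ as $t\to0$. Then \eqref{Hid} holds for almost every $t\in(0,t_0)$.
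\end{lemma}

\begin{proof}
Use the chain rule with $\beta_\eta(z)=\int_0^z\ln(y+\eta)\d y$, integrate, and let $\eta\downarrow0$. The terms $\beta_\eta(f^\pm)$ and the loss terms converge by dominated convergence. The gain terms $Q_+\ln(f^\pm+\eta)$ and the diffusion terms converge by monotone convergence. In the limiting identity the left side is not $-\infty$ and the right side is not $+\infty$. Hence $Q_+\ln f^\pm$ is integrable. The usual symmetrization is therefore legitimate, and it gives \eqref{Hid}.
\end{proof}

\subsection{An oscillatory integral}

\begin{lemma}\label{Losc}
Let $I$ be an interval and let $d\in C^1(I)$ satisfy $d'\ge\delta/2$ and $0<D\le|d|\le1$. Let $\psi'=\lambda(d+e)$, where $\lambda>0$ and $|e|\le\rho$. Then
\[
\Big|\int_Ie^{i\psi}\d s\Big|\le\frac3{\lambda D}+\frac{2\rho}\delta\ln\frac1D .
\]
\end{lemma}

\begin{proof}
Write $e^{i\psi}=(e^{i\psi})'/(i\lambda d)-(e/d)\,e^{i\psi}$. Integrate the first term by parts, using that $1/d$ is monotone. In the second term, take $d$ as the variable of integration.
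\end{proof}

\section{Uniform Bounds and Anomalous Dissipation: Proof of Main Theorem}\label{S4}

From now on $0<\nu\le1$ and $T\le1$. Constants do not depend on $\nu$ unless this is indicated.

\subsection{Estimates on the radiated field}

\begin{definition}
A planar field $G:[0,T]\times\T\to\R^6$ is \emph{tame} if the following holds for every $N$. First,
\begin{equation}\label{T1}
\|P_NG\|_{L^\infty_{t,x}}\le\log^4N,\qquad\|P_NG\|_{L^\infty_tL^2_x}\le N^{-1/5}.
\end{equation}
Second, there is a planar function $U_N(t,x,v)\in\R^6$ such that
\begin{equation}\label{T2}
\begin{aligned}
|U_N|+|\nabla_vU_N|+|\L U_N-P_NG|&\le N^{-1/5}\jv^{10},\\
|\nabla_{t,x,v}U_N|+|\nabla_{t,x,v}\nabla_vU_N|&\le N\jv^{10}.
\end{aligned}
\end{equation}
\end{definition}

The first key lemma says that densities with Gaussian bounds radiate tame fields.

\begin{lemma}\label{Lfield}
Let $\bar G$ be a planar field satisfying \eqref{T1}. Let $f^\pm$ be planar solutions of
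\[
(\L\pm K[F^0+\bar G]\cdot\nabla_v)f^\pm=S^\pm,\qquad f^\pm(0)=M,
\]
with $|f^\pm|+|S^\pm|\le C_*\jv e^{-|v|^2/4}$. Let $G$ solve the Amp\`ere and Faraday equations with current $\int v(f^+-f^-)\d v$ and zero initial data. If $T$ is small enough, depending only on $C_*$, then $G$ is tame.
\end{lemma}

\subsection{Gaussian barriers}

The second key lemma says that a tame field admits an almost conserved kinetic energy.

\begin{lemma}\label{Lweight}
Let $G$ be tame, let $|\tilde F|\le2$, let $J<\infty$, and let $K=\pm K[\tilde F+P_{\le J}G]$. There is a function $H=\frac12|v|^2+2+h$, with $h$ and $\nabla_vh$ Lipschitz in $(t,x,v)$, such that
\[
|h|+|\nabla_vh|\le1,\qquad|(\L+K\cdot\nabla_v)H|\le C\jv^2 .
\]
The constant $C$ is absolute.
\end{lemma}

Lemmas \ref{Lfield} and \ref{Lweight} are proved in \S\ref{S51} and \S\ref{S52}.

\begin{lemma}\label{Lbar}
There is $A_1=A_1(C_b)\ge1$ with the following property. Let $T\le1/(2A_1)$ and $\mu_t=e^{-(1-A_1t)|v|^2/2}$. Let $K$ be as in Lemma \ref{Lweight}, where now $J=\infty$ is allowed. Let $0\le\ell\lesssim\jv$ and $0\le S\le2e^6Q_+(\mu_t,\mu_t)$. Then
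\[
(\L+K\cdot\nabla_v+\ell)u=S,\qquad u(0)=M,
\]
has a solution with $0\le u\le e^3\mu_t$. It is the only solution bounded by a Gaussian.
\end{lemma}

\begin{proof}
For $J<\infty$ the fields are bounded. Existence in weighted $L^2$ spaces and the comparison principle are then classical. Put $g=e^{3-(1-A_1t)H}$, so that $\mu_t\le g\le e^3\mu_t$. We have $H\ge\frac12\jv^2$ and $|\nabla_vH|\le2\jv$. Hence Lemma \ref{Lweight} gives
\[
(\L+K\cdot\nabla_v)g\ge(\tfrac12A_1-C)\jv^2g .
\]
By Lemma \ref{LQ} the right side is at least $S$ if $A_1$ is large. So $0\le u\le g$. The case $J=\infty$ follows by taking a weak limit, since $P_{\le J}G\to G$ in $L^\infty_tL^2_x$. Uniqueness follows from \eqref{L2id}.
\end{proof}

\subsection{Solutions on a uniform time interval}

\begin{proposition}\label{Pex}
There are $T,C_1>0$, depending only on $C_b$, such that for all $\nu,\delta\in(0,1]$ there is a unique Gaussian solution $(f,F^0+G)$ on $[0,T]$. The field $G$ is tame, $f^\pm\le e^{3-|v|^2/4}$, and
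\begin{equation}\label{small}
\|f^\pm(t)-M\|+\|\Q^\pm(f(t))\|+\|G(t)\|\le C_1t,\qquad\|\p_tG\|_{L^\infty_tH^{-1}_x}\le C_1 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. An invariant set.} Let $\mathcal X$ be the set of planar pairs $(\bar f,\bar G)$ such that $0\le\bar f^\pm\le e^3\mu_t$ and $\bar G$ is tame. It contains $(M,M,0)$. Given $(\bar f,\bar G)\in\mathcal X$, let $f^\pm$ solve
\begin{equation}\label{iter}
(\L\pm K[F^0+\bar G]\cdot\nabla_v)f^\pm=Q_+(\bar f^\pm,\bar f^++\bar f^-)-Q_-(f^\pm,\bar f^++\bar f^-)=:S^\pm,\qquad f^\pm(0)=M .
\end{equation}
Let $G$ be the field radiated by $f$, as in Lemma \ref{Lfield}. By Lemma \ref{Lbar} we have $0\le f^\pm\le e^3\mu_t$, and $f$ is planar by uniqueness. So Lemma \ref{Lfield} applies with $C_*=C_*(C_b)$. Hence $(f,G)\in\mathcal X$ if $T$ is small.

\textbf{Step 2. Contraction.} Consider two solutions of \eqref{iter}, with indices $1$ and $2$, and mark their differences by a hat. In this step we assume only that $\bar G_1$ is tame, that $\bar G_2\in L^\infty_tL^2_x$, and that all densities are $\lesssim e^{-a_0|v|^2/2}$. On $\mathcal X$ we take $a_0=\frac12$.

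Let $a(t)=a_0-A_2t$ for $t\le a_0/(2A_2)$. Fix a sign. Let $H$ be given by Lemma \ref{Lweight} for $\pm K[F^0+P_{\le J}\bar G_1]$, and put $\varpi=e^{a(t)H}$. This weight is comparable to $e^{a(t)|v|^2/2}$, uniformly in $J$. For $u=\hat f^\pm$, the proof of Lemma \ref{Lchain} with a cutoff in $v$ gives
\begin{align*}
\frac{\d}{\d t}\iint u^2\varpi+2\nu\iint|\nabla_vu|^2\varpi={}&\iint u^2(\L\pm K[F^0+\bar G_1]\cdot\nabla_v)\varpi-4\nu\iint u\nabla_vu\cdot\nabla_v\varpi\\
&\pm2\iint f_2^\pm K[\hat{\bar G}]\cdot\nabla_v(u\varpi)+2\iint u\hat S^\pm\varpi .
\end{align*}
The first term on the right is at most
\[
(C-\tfrac12A_2)\iint\jv^2u^2\varpi+C\|P_{>J}\bar G_1\| .
\]
For the next two terms we use $|\nabla_v\varpi|\lesssim\jv\varpi$ and Young's inequality. For the last one we use Lemma \ref{LQ}. We sum over the signs, multiply by $e^{-Rt}$, integrate in time, and let $J\to\infty$. For large $A_2$ this gives
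\[
A_2\int e^{-Rt}\|\jv\hat f\|_{a(t)}^2\d t\le C\int e^{-Rt}\Big(\|\jv\hat{\bar f}\|_{a(t)}^2+\nu^{-1}\|\hat{\bar G}\|^2\Big)\d t,
\]
where $C$ does not depend on $A_2$, $R$ or $\nu$. Maxwell's equations give $\|\hat G(t)\|\lesssim\int_0^t\|\hat f\|_{a(s)}\d s$. Hence
\[
\int e^{-Rt}\|\hat G\|^2\d t\lesssim R^{-2}\int e^{-Rt}\|\hat f\|_{a(t)}^2\d t .
\]
Take $R=1/\nu$, and take $A_2$ large, independently of $\nu$. Then $(\bar f,\bar G)\mapsto(f,G)$ is a contraction for the norm with square $\int e^{-Rt}(\|\jv f\|_{a(t)}^2+R\|G\|^2)\d t$.

So the iterates converge if $T\le1/(4A_2)$. The limit solves \ref{VMB}, where the Gauss laws follow from the conservation of charge. It inherits the Gaussian bound and \eqref{T1}, so $G$ is tame by Lemma \ref{Lfield}. Any other Gaussian solution, planar or not, can be taken as the solution with index $2$. The two solutions then agree on successive time intervals of a fixed length. This proves uniqueness.

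\textbf{Step 3. Proof of \eqref{small}.} The bounds on $G$ hold because the current is bounded. The functions $u^\pm=f^\pm-M$ vanish initially and solve
\[
(\L\pm K[F^0+G]\cdot\nabla_v)u^\pm=\Q^\pm(f)-\Q^\pm(M,M)\pm(E\cdot v)M+\nu\Delta_vM .
\]
The last two terms are bounded in $\|\cdot\|_{1/2}$. In the weighted identity of Step 2, the collision terms are absorbed by the term containing $A_2$. Therefore $\|u^\pm(t)\|_{1/4}\lesssim t$. Lemma \ref{LQ} with $a=\frac18$ and duality now give $\|\Q^\pm(f(t))\|\lesssim t$.
\end{proof}

\subsection{Anomalous dissipation in a tame field}

The next proposition is the core of the paper. It is proved in \S\ref{S53}.

\begin{proposition}\label{Pan}
Let $\delta\in(0,1]$, and let $T,C_1$ be as above. There is $t_0\in(0,T]$ such that for each $t\in(0,t_0]$ there is $\nu_0>0$ with the following property. Let $\nu\le\nu_0$, and let $G$ be any tame field which satisfies the bounds on $G$ in \eqref{small}. Let $u$ be the solution of
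\begin{equation}\label{lin}
(\L+K[F^0+G]\cdot\nabla_v)u=0,\qquad u(0)=M,
\end{equation}
given by Lemma \ref{Lbar}. Then $\|M\|^2-\|u(t)\|^2\ge t^{31/10}$.
\end{proposition}

\subsection{Passing to the limit: proof of Theorem \ref{Main}}

Part (1) is contained in Proposition \ref{Pex}.

For part (2), let $u_\nu$ solve \eqref{lin} with $G=G_\nu=F_\nu-F^0$. Fix $t\le t_0$. By Proposition \ref{Pan} and \eqref{L2id}, for small $\nu$,
\[
2\nu\int_0^t\|\nabla_vu_\nu\|^2\d s\ge t^{31/10}.
\]
The difference $f_\nu^+-u_\nu$ solves the same linear equation, with zero datum and source $\Q^+(f_\nu)$. By \eqref{L2id} and \eqref{small},
\[
\nu\int_0^t\|\nabla_v(f^+_\nu-u_\nu)\|^2\d s\lesssim\Big(\int_0^t\|\Q^+(f_\nu)\|\d s\Big)^2\lesssim t^4 .
\]
Hence $\nu\int_0^t\|\nabla_vf_\nu^+\|^2\d s\ge\frac14t^{31/10}-Ct^4$. Since $f_\nu^+\le e^3$, this gives \eqref{anomaly} for all small $t$.

We turn to part (3). By \eqref{T1} and \eqref{small}, the family $G_\nu$ is relatively compact in $C([0,T];L^2)$. By the equation, $f_\nu$ is weakly equicontinuous in time. So convergent subsequences exist, and the force terms pass to the limit.

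For the collision terms we use the averaging lemma of \cite{DL-VM}. It states that if $(\p_t+v\cdot\nabla_x)u=S_0+\div_vS_1$, with $u,S_0,S_1$ bounded in $L^2$, then $\int u\phi(v)\d v$ is bounded in $H^{1/4}_{\rm loc}$ for each $\phi\in C_c^\infty$. Here $S_1=\mp K[F_\nu]f_\nu^\pm+\nu\nabla_vf^\pm_\nu$ is bounded in $L^2$ by \eqref{L2id}. Thus the velocity averages of $f^\pm_\nu$ converge strongly. Testing with tensor products and using the Gaussian bound, we see that each product $g_\nu(v)h_\nu(v_*)$ of two components of $f_\nu$ converges weakly in $L^1(b\d\sigma\d v_*\d v\d x\d t)$ to the corresponding product for $f$. The same holds for the post-collisional products. Hence $(f,F)$ is a Gaussian solution with $\nu=0$.

The charge and the current are bounded, and $F\in C_tL^2$. So the conservation laws follow by testing with $1,v,|v|^2$ and using the energy and momentum identities for Maxwell's equations.

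The functions $z\ln z$ and $(y-z)\ln(y/z)$ are convex. Hence $\mathcal H(f(t))$ and $\int_0^t\mathcal D(f)\d s$ are lower semicontinuous under the convergences above. Now \eqref{strict} follows from Lemma \ref{Lent} and \eqref{anomaly}. Finally, $\|f^\pm(t)-M\|\le C_1t$. If $f$ were renormalized on some interval $(0,t)$, Lemma \ref{Lent} would contradict \eqref{strict}. The proof of Theorem \ref{Main} is complete. \qed

\section{Detailed Proofs of the Key Estimates}\label{S5}

\subsection{Estimates on the Radiated Field: Proof of Lemma \ref{Lfield}}\label{S51}

Constants depend only on $C_*$, and all frequencies $\xi$ lie in $\mathbb Z^2\times\{0\}$. It suffices to prove \eqref{T1} and \eqref{T2} for $N\ge N_*(C_*)$ and all $T\le1$. Indeed, $\|G\|\lesssim T$. So by Bernstein's inequality both conditions hold for $N<N_*$, with $U_N=0$, once $T$ is small.

Put $f=f^+-f^-$, $S=S^+-S^-$ and $\Phi=-K[F^0+\bar G](f^++f^-)$. Then
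\[
\L f=S+\div_v\Phi,\qquad f(0)=0 .
\]
Maxwell's equations read
\[
\p_tG+i|D|(\Pi_+-\Pi_-)G=-\Big(\int vf\d v,\,0\Big).
\]
Here $\Pi_\pm(\xi)$ are the projections on the transverse modes, which are smooth and homogeneous of degree zero. The longitudinal part $\Pi_0G$ is a gradient electric field. Its divergence is $\int f\d v-\int_0^t\!\int S\d v\d s$, which is bounded. Hence $\|P_N\Pi_0G\|_{L^\infty}\lesssim N^{-1}$. Moreover $\Pi_-G=\overline{\Pi_+G}$. It remains to study $u=P_N\Pi_+G$.

\textbf{Step 1. A resolvent.} Let $\lambda=N^{1/2}\log^2N$ and $\Omega=|\xi|-v\cdot\xi$. Define
\[
\mathfrak m(\xi,v)=\int_0^\infty\exp\big(-\lambda s+i\Omega s-\tfrac13\nu|\xi|^2s^3\big)\d s .
\]
Since $\Delta_ve^{i\Omega s}=-s^2|\xi|^2e^{i\Omega s}$, we have
\begin{equation}\label{res}
(\lambda-i\Omega-\nu\Delta_v)\mathfrak m=1 .
\end{equation}
Regard $\mathfrak m$ as a function of $\Omega$ and $a=\nu|\xi|^2$. Rotate the contour by the angle $\frac\pi{12}\operatorname{sgn}\Omega$. This gives
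\[
|(a\p_a)^l\p_\Omega^k\mathfrak m|\le C_{k,l}(\lambda+|\Omega|)^{-1-k}.
\]

Use a smooth angular partition of unity to write $u=\sum_\omega u_\omega$. Here $\omega$ runs over $O(N^{1/2})$ equally spaced planar directions. The spectrum of $u_\omega$ lies in the sector $|\xi|\sim N$, $|\xi/|\xi|-\omega|\lesssim N^{-1/2}$. Put $D_\omega=\lambda+N|1-v\cdot\omega|$. With $\xi=\xi_\parallel\omega+\xi_\perp\omega^\perp$ we have
\[
\Omega=(|\xi|-\xi_\parallel)+\xi_\parallel(1-v\cdot\omega)-\xi_\perp v\cdot\omega^\perp .
\]
On the sector, $|\xi|-\xi_\parallel$ is bounded, and so are all its derivatives in the rescaled variables $(\xi_\parallel/N,\xi_\perp/N^{1/2})$. Hence the rescaled derivatives of $\Omega$ are $\lesssim\jv D_\omega$, and $\lambda+|\Omega|\gtrsim D_\omega/\jv$. In two dimensions, three rescaled derivatives of a symbol control the $L^1$ norm of its kernel. Therefore, on functions with spectrum in the sector,
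\begin{equation}\label{mult}
\|e^{-it|D|}\|_{L^\infty\to L^\infty}\lesssim1\quad(|t|\le1),\qquad\|\nabla_v^k\mathfrak m(D,v)\|_{L^\infty\to L^\infty}\lesssim\frac{\jv^9N^k}{D_\omega^{1+k}}\quad(k\le2).
\end{equation}

\textbf{Step 2. Proof of \eqref{T1}.} We have $(\p_t+i|D|)u_\omega=-\int A_\omega(D)vf\d v$, where $A_\omega$ is a matrix symbol adapted to the sector. Put
\[
z_\omega=\int\mathfrak m(D,v)A_\omega(D)vf\d v,\qquad\tilde u_\omega=u_\omega-z_\omega .
\]
Use the equation for $f$, integrate by parts in $v$, and apply \eqref{res}. This gives $(\p_t+i|D|)\tilde u_\omega=-r_\omega$ and $\tilde u_\omega(0)=0$, where
\[
r_\omega=\int\Big[(\lambda\mathfrak mA_\omega v+2\nu A_\omega\nabla_v\mathfrak m)f+\mathfrak mA_\omega v\,S-\sum_i\p_{v_i}(\mathfrak mA_\omega v)\Phi_i\Big]\d v .
\]
By \eqref{T1}, $|P_{\le N^{10}}\bar G|\lesssim\log^5N$ and $\|P_{>N^{10}}\bar G\|\lesssim N^{-2}$. We use Bernstein's inequality for the second part, and obtain
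\[
\|A_\omega(D)\Phi\|_{L^\infty_x}\lesssim\jv^2e^{-|v|^2/4}\log^5N .
\]
Against any weight $\jv^Ce^{-|v|^2/4}$, the integral of $D_\omega^{-1}$ is $\lesssim N^{-1}\log N$, and that of $ND_\omega^{-2}$ is $\lesssim\lambda^{-1}$. Thus \eqref{mult} and Duhamel's formula give
\begin{equation}\label{cap}
\|z_\omega\|_{L^\infty}\lesssim\frac{\log N}N,\qquad\|r_\omega\|_{L^\infty}+\|\tilde u_\omega\|_{L^\infty}\lesssim\frac{\lambda\log N}N+\frac{\log^5N}\lambda\lesssim\frac{\log^3N}{N^{1/2}} .
\end{equation}
Summing over $\omega$ gives $\|u\|_{L^\infty}\lesssim\log^3N$. Almost orthogonality gives $\|u\|\lesssim N^{-1/4}\log^3N$. This proves \eqref{T1} for large $N$.

\textbf{Step 3. Proof of \eqref{T2}.} Let $U_N=2\operatorname{Re}\sum_\omega\mathfrak m(D,v)\tilde u_\omega$. By \eqref{res},
\[
\L(\mathfrak m\tilde u_\omega)-u_\omega=-\mathfrak mr_\omega-\lambda\mathfrak m\tilde u_\omega-z_\omega .
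\]
For any $v$ and $\eta>0$, the planar directions with $|1-v\cdot\omega|\le\eta$ fill at most two arcs, of total length $\lesssim\eta^{1/2}$. Summing over dyadic $\eta\ge\lambda/N$, we find
\[
\sum_\omega D_\omega^{-1}\lesssim\lambda^{-1/2},\qquad\sum_\omega ND_\omega^{-2}\lesssim N\lambda^{-3/2}.
\]
With \eqref{mult} and \eqref{cap}, this yields
\[
|U_N|+|\nabla_vU_N|+|\L U_N-P_NG|\lesssim\jv^9N^{-1/4}\log^4N .
\]
One more derivative of $U_N$ or $\nabla_vU_N$ costs at most a factor $CN$. For $\p_t$ this follows from the equation for $\tilde u_\omega$. Hence \eqref{T2} holds for large $N$. \qed

\subsection{The Corrected Kinetic Energy: Proof of Lemma \ref{Lweight}}\label{S52}

Let $\zeta\in C_c^\infty(\R^3;[0,1])$ equal $1$ on the unit ball. Put
\[
\zeta_N=\zeta(N^{-1/200}v),\qquad K_N=\pm K[P_NG],\qquad W_N=\pm\zeta_NK[U_N].
\]
By \eqref{T2},
\begin{equation}\label{WN}
\jv\big(|W_N|+|\nabla_vW_N|+|\L W_N-\zeta_NK_N|\big)\lesssim N^{-\frac15+\frac{12}{200}}\le N^{-1/8}.
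\end{equation}
The functions $\jv W_N$ and $\jv\nabla_vW_N$ have Lipschitz constants $\lesssim N^2$. By interpolation, their norms in $\mathcal C=C^{1/40}_{t,x,v}$ are $\lesssim N^{-1/16}$.

Let $\mathsf S_N$ denote mollification in $(t,x,v)$ at the scale $N^{-1/20}$, where functions are extended by their end values outside $[0,T]$. For a vector field $p\in\mathcal C$ define
\[
h[p]=-\sum_{N_*\le N\le J}W_N\cdot(v+\mathsf S_Np).
\]
Since $\frac1{16}-\frac1{20}=\frac1{80}$, we have
\[
\|h[p]\|_{\mathcal C}+\|\nabla_vh[p]\|_{\mathcal C}\lesssim N_*^{-1/80}(1+\|p\|_{\mathcal C}).
\]
So for a large absolute constant $N_*$, the affine map $p\mapsto\nabla_vh[p]$ is a contraction. Let $p$ be its fixed point and let $h=h[p]$. Then $\nabla_vh=p$ and $\|h\|_{\mathcal C}+\|p\|_{\mathcal C}\le1$. The sum is finite, so $h$ and $\nabla_vh$ are Lipschitz.

We have $|\nabla_v\mathsf S_Np|\lesssim N^{1/20}$ and $|\L\mathsf S_Np|\lesssim\jv N^{1/10}$. By \eqref{WN} it follows that
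\[
\L h=-\sum_{N_*\le N\le J}\zeta_NK_N\cdot(v+\mathsf S_Np)+O(1).
\]
Since $(v\times B)\cdot v=0$, every field $F$ satisfies $|K[F]\cdot(v+p)|\lesssim\jv|F|$. Hence $\tilde F$ and the frequencies $N<N_*$ contribute $O(\jv)$, and
\[
(\L+K\cdot\nabla_v)H=O(\jv)+\sum_{N_*\le N\le J}\Big[(1-\zeta_N)K_N\cdot(v+p)+\zeta_NK_N\cdot(p-\mathsf S_Np)\Big].
\]
The first term in the bracket vanishes unless $N\le|v|^{200}$. By \eqref{T1} its sum is $\lesssim\jv\log^5(2+|v|)\lesssim\jv^2$. The second term is $\lesssim\jv N^{-1/800}\log^4N$, which is summable. \qed

\subsection{The Resonant Cascade: Proof of Proposition \ref{Pan}}\label{S53}

Constants may now depend on $\delta$ and $C_1$. A term $o(1)$ in an exponent of $N_m$ tends to zero as $m\to\infty$, uniformly in $\nu$, $G$ and the trajectory. Let $q$ be a large integer and $\tau=\tau_q=9\theta_q/\delta$. We shall prove that
\begin{equation}\label{goal}
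\|M\|^2-\|u(\tau)\|^2\gtrsim q^{-8}\theta_qw_q^2\qquad\text{whenever }\nu\le w_q^2/\theta_q .
\end{equation}
This implies the proposition. Indeed, given a small $t$, choose $q$ with $\tau_q\le t<\tau_{q-1}$. Then $t=N_q^{-0.49+o(1)}$, while the right side of \eqref{goal} is $N_q^{-1.51+o(1)}$. It remains to note that $1.51/0.49<3.1$ and that $\|u(t)\|$ is nonincreasing.

Let $n\ge q$ be the largest integer with $\nu\le w_n^2/\theta_n$. Then
\begin{equation}\label{noise}
\nu\theta_m\le w_m^2\quad(q\le m\le n),\qquad\nu\theta_{n+1}>w_{n+1}^2 .
\end{equation}
Let $J\ge N_n$. We keep only the terms with $j,m\le J$ in $\chi$ and in $F^0$, and we replace $G$ by $P_{\le J}G$, without changing notation. By Lemma \ref{Lbar}, the corresponding solutions converge weakly to $u$ at each time as $J\to\infty$. So by lower semicontinuity it suffices to prove \eqref{goal} for the truncated fields, uniformly in $J$.

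\medskip\noindent\textbf{Step 1. Backward characteristics and a good event.}
Let $K=K[F^0+G]$, and let $\W$ be a Brownian motion in $\R^3$. For $0\le s\le\tau$ let $Z=(X,V)$ solve
\begin{equation}\label{SDE}
\d X=-V\d s,\qquad\d V=-K(\tau-s,X,V)\d s+\sqrt{2\nu}\d\W,\qquad Z(0)=z .
\end{equation}
The drift is locally Lipschitz, divergence-free, and of linear growth. Hence the flow preserves Lebesgue measure, and $u(\tau,z)=\mathbb E\,M(V(\tau))$. Consequently
\begin{equation}\label{FDR}
\|M\|^2-\|u(\tau)\|^2=\int\mathbb E\,|M(V(\tau))-u(\tau,z)|^2\d z .
\end{equation}
From now on $z$ is random, independent of $\W$, and uniformly distributed in
\[
\mathcal B=\T\times[1,1+\theta_q]\times[1,2]\times[0,1].
\]
The law of $Z(s)$ has density at most $1/|\mathcal B|$, and $\tau\lesssim|\mathcal B|$. So for every $\phi\ge0$,
\begin{equation}\label{occ}
\mathbb E\int_0^\tau\phi(\tau-s,Z(s))\d s\lesssim\sup_{t\le\tau}\|\phi(t)\|_{L^1_{x,v}} .
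\end{equation}
Fields and phases along a trajectory are always evaluated at $(\tau-s,X(s))$.

Let $s_*$ be the first time at which $V_1=1-4\theta_{n+1}$, or $s_*=\tau$ if there is no such time. Define the slabs
\[
\Sigma_m=\{v:\ |v_1-1|\le20\theta_m,\ 0.9\le v_2\le2.1,\ |v_3|\le2\}.
\]
Put $G_{q-1}=0$. For $q\le m\le n$ put
\[
G_m=P_{\le N_m^{1/5}}G,\qquad R_m=|G-G_m|+|G-G_{m-1}| .
\]
Use \eqref{T1}, \eqref{small} and Bernstein's inequality in two dimensions. On $[0,\tau]$ they give
\begin{equation}\label{Gm}
\|R_m\|\le N_m^{-4\alpha+o(1)},\qquad|\nabla_{t,x}G_m|\lesssim N_m^{2/5}.
\end{equation}
Let $\ell_m=m^{-2}N_m^{-1/2}$. The \emph{good event} is that $\sqrt{2\nu}\,|\W|\le qw_q$ on $[0,\tau]$, and that the following hold for all $q\le m\le n$.
\begin{itemize}
\item[(G1)] $\sqrt{2\nu}\,|\W(s_*+s)-\W(s_*)|\le mw_m$ for $0\le s\le9\theta_m/\delta$.
\item[(G2)] $\int_0^\tau\mathbf 1_{V\in\Sigma_m}R_m\d s\le\theta_mN_m^{-3\alpha}$.
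\item[(G3)] The trajectory spends time at most $\ell_m/4$ in the set where
\[
V\in\Sigma_m,\qquad|1-V\cdot\omega_m|\le\ell_m,\qquad\operatorname{dist}(\psi_m,\pi\mathbb Z)\le2m^{-2}.
\]
\end{itemize}
By \eqref{noise} and Doob's inequality, (G1) fails with probability $\lesssim m^{-2}$, and the bound on $[0,\tau]$ fails with probability $\lesssim q^{-2}$. By \eqref{occ} and Markov's inequality, (G2) fails with probability $\lesssim N_m^{-\alpha/2}$, and (G3) with probability $\lesssim m^{-2}$. So the good event has probability $1-O(1/q)$.

\medskip\noindent\textbf{Step 2. The passage through the resonances.}
We work on the good event. By \eqref{m0} and \eqref{force},
\begin{equation}\label{sweep}
|K[F^0]-\delta e_1|\le\delta/10\qquad\text{for }v\in\Sigma_q .
\end{equation}
While $V\in\Sigma_q$, the noise and the field $G$ change $V$ by $o(\theta_q)$, since $|G|\le R_q$. It follows that $|V(s)-V(0)|\le11\theta_q$ on $[0,\tau]$. Hence $V$ stays in $\Sigma_q$, and $s_*\le3\theta_q/\delta$. Define
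\[
s_q=\tau,\qquad s_m=s_*+6\theta_m/\delta\quad(q<m\le n+1),
\]
and the intervals
\[
J_m=[s_*,s_m]\quad(q\le m\le n+1),\qquad I_m=[s_{m+1},s_m]\quad(q\le m\le n).
\]
Write $v_*=V(s_*)$ and $p_*=(\tau-s_*,X(s_*))$. We claim that for $q\le m\le n$,
\begin{equation}\label{claim}
|V-v_*|\le11\theta_m\ \text{ on }J_m,\qquad|G_m(p_*)-G_{m-1}(p_*)|\lesssim N_m^{-3\alpha}.
\end{equation}
Assume this for all smaller indices. Then $|G_{m-1}(p_*)|\lesssim N_q^{-3\alpha}$. By \eqref{Gm}, both $G_{m-1}$ and $G_m$ vary along $J_m$ by $O(\theta_mN_m^{2/5})=O(N_m^{-3\alpha})$. As long as $V\in\Sigma_m$, the noise and $G-G_{m-1}$ change $V$ by $o(\theta_m)$ on $J_m$, by (G1) and (G2). With \eqref{sweep}, a continuity argument gives the first bound, and so $V\in\Sigma_m$ on $J_m$. Averaging $|G_m-G_{m-1}|\le R_m$ over $J_m$ then gives the second bound.

Put $\gamma=e_1\cdot K[F^0+G_n](p_*,v_*)$, so that $\frac34\delta\le\gamma\le\frac54\delta$. Fix $m\in[q,n]$. On $J_m$ define
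\[
V^\flat(s)=v_*-\int_{s_*}^sK[F^0+G_m]\d s',\qquad d_l=1-V^\flat\cdot\omega_l\quad(l\ge m_0),
\]
where the integral is taken along $Z$. By (G1) and (G2),
\begin{equation}\label{flat}
|V-V^\flat|\lesssim mw_m\quad\text{on }J_m .
\end{equation}
By \eqref{sweep}, \eqref{claim} and the H\"older continuity of $F^0$,
\begin{equation}\label{dl}
\tfrac12\delta\le d_l'\le\tfrac32\delta,\qquad d_m'=\gamma+O(N_m^{-\alpha/3}).
\end{equation}
Also $|d_l-(1-V_1^\flat)+\theta_lV_2^\flat|\le\theta_l^2$. Hence $d_m$ has exactly one zero $r_m$ in $J_m$, and
\begin{equation}\label{rm}
r_m-s_{m+1}=\theta_m\frac{v_{*2}}\gamma\big(1+O(2^{-m/2})\big),\qquad s_m-r_m\gtrsim\theta_m .
\end{equation}
The other waves are not resonant on $I_m$:
\begin{equation}\label{nonres}
|d_l|\gtrsim\theta_l\quad(l<m),\qquad|d_l|\gtrsim\theta_{m+1}\quad(l>m).
\end{equation}
For $m=n$, the bounds \eqref{nonres} also hold on $J_{n+1}$, and there $|d_n|\gtrsim\theta_n$ as well.

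Along the trajectory, $\frac{\d}{\d s}\psi_l=|k_l|(1-V\cdot\omega_l)$. Let $\varphi_m$ be the value of $\psi_m$ at $s=r_m$. For $|s-r_m|\le\ell_m/4$, \eqref{flat} and \eqref{dl} give $|1-V\cdot\omega_m|\le\ell_m$ and $|\psi_m-\varphi_m|\lesssim m^{-4}$. Therefore (G3) implies
\begin{equation}\label{corner}
\operatorname{dist}(\varphi_m,\pi\mathbb Z)>m^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 3. A second trajectory.}
Let $\Gamma=\Gamma(v_{*2},\gamma)$ be the number defined in \eqref{Gamma}. It lies between two positive constants. Put
\[
Y_q=q^{-4},\qquad Y_{m+1}=\frac{Y_m}{\Gamma m}.
\]
For large $q$ we have
\begin{equation}\label{Y}
N_m^{-o(1)}\le Y_m\le q^{-4}2^{q-m}.
\end{equation}
Define the control
\[
c(s)=\frac{w_{n+1}Y_{n+1}}{|J_{n+1}|}\,\mathbf 1_{J_{n+1}}(s)\,e_1
\]
if $s_*\le3\theta_q/\delta$, $v_*\in\Sigma_q$ and $\frac34\delta\le\gamma\le\frac54\delta$. Otherwise let $c=0$. The control is determined at the stopping time $s_*$, so it is adapted. By \eqref{noise}, $\frac1{2\nu}\int|c|^2\d s\le1$.

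Let $\tilde Z=(\tilde X,\tilde V)$ solve \eqref{SDE} with the same $z$, and with $\W$ replaced by $\W+(2\nu)^{-1/2}\int_0^sc$. Girsanov's theorem and the Cauchy-Schwarz inequality give, for every measurable set $\mathcal A$ of paths,
\begin{equation}\label{Gir}
\mathbb P(\tilde Z\in\mathcal A)\le e^{1/2}\,\mathbb P(Z\in\mathcal A)^{1/2}.
\end{equation}
Let $\mathcal E$ be the event that the good event occurs and that $\tilde Z$ also satisfies (G2) for all $q\le m\le n$. By \eqref{Gir}, $\mathbb P(\mathcal E)\ge\frac12$ for large $q$. In Steps 4 and 5 we work on $\mathcal E$. We write $\hat X=\tilde X-X$ and $\hat V=\tilde V-V$, with positions lifted to $\R^3$. Both differences vanish up to time $s_*$.

\medskip\noindent\textbf{Step 4. One kick.}
Fix $m\in[q,n]$ and write $N=N_m$. Suppose that $|\hat V|\le mw_m$ on $[s_*,s]$, for some $s\in I_m$. On this interval both trajectories lie in $\Sigma_m$ and satisfy \eqref{flat}, with the same $V^\flat$. So Lemma \ref{Losc} applies along both to each phase $j\psi_l$, with $d=d_l$, $\lambda=j|k_l|$ and $\rho\lesssim mw_m$.

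We estimate the contributions to $\hat V(s)-\hat V(s_{m+1})$. The harmonic $j$ of the wave $l$ has amplitude $\lesssim j^{-5/4}(jN_l)^{-\alpha}$.

\emph{The rough part of $G$.} By (G2), the field $G-G_m$ contributes $O(\theta_mN^{-3\alpha})=O(w_mN^{-\alpha/2})$.

\emph{The slow fields.} These are $\delta e_1$, $G_m$, and the harmonics with $l<m$ and $jN_l\le N^{1-3\alpha/2}$. Their sum is bounded along $Z$. Its Lipschitz constant in $x$ is at most $N^{(1-\alpha)(1-3\alpha/2)+o(1)}$. Since $|\hat X|\lesssim m\theta_mw_m$, they contribute at most
\[
Cmw_m\big(\theta_m+\theta_m^2N^{(1-\alpha)(1-3\alpha/2)+o(1)}\big)\lesssim w_mN^{-\alpha/3}.
\]

\emph{The fast non-resonant waves.} These are the remaining harmonics with $l\ne m$. We treat each trajectory separately. In the vector factor of \eqref{force} we replace $v$ by $v_*$. The cost is $O(\theta_m^2)=O(w_m)$ times the amplitude. Then we use Lemma \ref{Losc} and \eqref{nonres}.

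For $l<m$ put $\lambda=jN_l>N^{1-3\alpha/2}$. By \eqref{sizes}, $\lambda\theta_l\ge\lambda^{1/2+\alpha}$. So the harmonic contributes at most
\[
Cj^{-5/4}\lambda^{-\alpha}\big(\lambda^{-\frac12-\alpha}+w_mN^{o(1)}\big)\lesssim j^{-5/4}w_mN^{-0.22\alpha}.
\]
Here we used $(\frac12+2\alpha)(1-\frac32\alpha)=\frac12+1.22\alpha$. For $l>m$ we have $(N_l\theta_{m+1})^{-1}\lesssim w_m$, so the harmonic contributes at most $j^{-5/4}\eps_lw_mN^{o(1)}$. The sum over all these harmonics is $O(w_mN^{-\alpha/5})$.

\emph{The resonant wave.} Along both trajectories, $(v-\omega_m)\times e_3=v_{*2}e_1+O(\theta_m)$. Let $\tilde\psi_m$ denote the phase along $\tilde Z$. We have shown that
\begin{equation}\label{diff}
\hat V(s)=\hat V(s_{m+1})-\delta\eps_mv_{*2}e_1\int_{s_{m+1}}^s\big(\chi(\tilde\psi_m)-\chi(\psi_m)\big)\d s'+O(w_mN^{-\alpha/5}).
\end{equation}
Apply Lemma \ref{Losc} where $|s'-r_m|\ge N^{-1/2}$, and the trivial bound elsewhere. This shows that the integral is $O(N^{-1/2})$, so that
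\begin{equation}\label{boot}
|\hat V(s)|\le|\hat V(s_{m+1})|+Cw_m .
\end{equation}

For a sharper formula let $D=N^{-\frac12+\frac\alpha{20}}$. By Lemma \ref{Losc}, the region $|s'-r_m|\ge D$ contributes $O(N^{-\frac12-\frac\alpha{20}})$ to the integral. For $|y|\le D$, \eqref{flat} and \eqref{dl} give
\[
\psi_m(r_m+y)=\varphi_m+\tfrac12|k_m|\gamma y^2+O(N^{-7\alpha/30}).
\]
Since $\chi$ is $\frac12$-H\"older, dropping the last term changes the integral by $O(DN^{-7\alpha/60})=O(N^{-\frac12-\frac\alpha{15}})$. Now apply Fresnel's formula $\int_\R e^{i\lambda y^2/2}\d y=e^{i\pi/4}\sqrt{2\pi/\lambda}$ to each harmonic in \eqref{chi}. Since $J\ge N$, we get
\[
\int_{-D}^D\chi\big(\varphi_m+\tfrac12|k_m|\gamma y^2\big)\d y=\sqrt{\frac{2\pi}{N\gamma}}\,\Lambda(\varphi_m)+O(N^{-\frac12-\frac\alpha{20}}).
\]
The same holds along $\tilde Z$, with $\tilde\varphi_m=\varphi_m+k_m\cdot\hat X(r_m)$ in place of $\varphi_m$. Hence, for $|s-r_m|\ge D$,
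\begin{equation}\label{kick}
\hat V_1(s)=\hat V_1(s_{m+1})-\mathbf 1_{s>r_m}\,\delta v_{*2}\sqrt{\frac{2\pi}\gamma}\,w_m\big(\Lambda(\tilde\varphi_m)-\Lambda(\varphi_m)\big)+O(w_mN^{-\alpha/20}).
\end{equation}

On $J_{n+1}$ the same estimates apply with $m=n$. There the control acts, and the wave $n$ is non-resonant too. A continuity argument gives
\begin{equation}\label{start}
\hat V(s)=\int_{s_*}^sc\d s'+O(w_nN_n^{-\alpha/5})\qquad\text{on }J_{n+1}.
\end{equation}

\medskip\noindent\textbf{Step 5. Amplification.}
Put $y_m=\hat V_1(s_m)/w_m$. We prove by downward induction on $m=n+1,\dots,q$ that
\begin{equation}\label{ind}
\sup_{J_m}|\hat V|\le mw_m,\qquad|\hat X_1(s_m)|\le m\theta_mw_mY_m,\qquad|y_m|=Y_m\prod_{l=m}^{n+1}\big(1+O(2^{-l/3})\big).
\end{equation}
For large $q$ the product lies in $[\frac12,2]$. By \eqref{sizes} and \eqref{Y}, the additive errors of Step 4 are negligible:
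\begin{equation}\label{negl}
w_mN_m^{-\alpha/20}\le2^{-m}w_{m+1}Y_{m+1}.
\end{equation}
In particular, \eqref{start} gives \eqref{ind} for $m=n+1$.

Assume \eqref{ind} for $m+1$. Then $|\hat V|\le w_m$ on $J_{m+1}$. By \eqref{boot} and continuity, $|\hat V|\lesssim w_m$ on $J_m$, and Step 4 applies on all of $I_m$. This gives the first bound in \eqref{ind}.

Next integrate \eqref{kick} from $s_{m+1}$ to $r_m$. The last interval of length $D$ contributes $O(Dw_m)=O(\theta_mw_mN_m^{-\alpha/2})$. Using \eqref{rm}, \eqref{negl} and the bound on $\hat X_1(s_{m+1})$, we find
\[
\hat X_1(r_m)=-\theta_m\frac{v_{*2}}\gamma\,w_{m+1}y_{m+1}\big(1+O(2^{-m/3})\big).
\]
The component $\hat X_2$ changes the phase by $O(N_m\theta_m^2w_m)=O(N_m^{-1/4})$. By \eqref{sizes} it follows that
\[
\tilde\varphi_m-\varphi_m=-m\frac{v_{*2}}\gamma\,y_{m+1}\big(1+O(2^{-m/3})\big).
\]
This is $O(Y_m)$, and by \eqref{Y} it is smaller than $m^{-2}$ in modulus. By \eqref{corner}, $\Lambda$ is therefore affine between the two phases, with slope $\pm\frac\pi4$. Now \eqref{kick} at $s=s_m$, together with \eqref{m0} and \eqref{negl}, gives
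\[
|y_m|=\Gamma m\,|y_{m+1}|\big(1+O(2^{-m/3})\big).
\]
This is the third statement in \eqref{ind}. Finally, integrating \eqref{kick} over $I_m$ gives $|\hat X_1(s_m)|\lesssim\theta_mw_mY_m$. The induction is complete.

\medskip\noindent\textbf{Step 6. Conclusion.}
By \eqref{diff} and \eqref{start}, the components $\hat V_2(\tau)$ and $\hat V_3(\tau)$ are $O(w_qN_q^{-\alpha/5})$. By \eqref{ind}, $|\hat V_1(\tau)|$ is comparable to $q^{-4}w_q$. On $\Sigma_q$ we have $|\p_{v_1}M|\gtrsim1$. So there is a constant $c_0>0$ such that
\[
|M(\tilde V(\tau))-M(V(\tau))|\ge2c_0q^{-4}w_q\qquad\text{on }\mathcal E .
\]
Let $\mathcal A$ be the set of paths for which $|M(V(\tau))-u(\tau,Z(0))|\ge c_0q^{-4}w_q$. The two trajectories start at the same point. Hence on $\mathcal E$ at least one of them lies in $\mathcal A$. By \eqref{Gir},
\[
\tfrac12\le\mathbb P(Z\in\mathcal A)+e^{1/2}\,\mathbb P(Z\in\mathcal A)^{1/2},
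\]
and so $\mathbb P(Z\in\mathcal A)\ge\frac1{30}$. Now \eqref{FDR} gives
\[
\|M\|^2-\|u(\tau)\|^2\ge\tfrac1{30}\,|\mathcal B|\,c_0^2q^{-8}w_q^2 .
\]
This is \eqref{goal}, and the proof of Proposition \ref{Pan} is complete. \qed

\end{document}
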